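\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\hatc}{\hat{\mathbb{C}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A characterization of rigid circle domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a circle domain is conformally rigid if and only if every function of finite \emph{transboundary energy} satisfies an upper gradient inequality on almost every horizontal and vertical line. This replaces the characterization by removability that was conjectured by He and Schramm and disproved by Rajala.

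As an application we determine how small the disks of a counterexample can be. A rigid circle domain whose radii satisfy $\sum_j 1/\log(1/r_j)<\infty$ has removable boundary. On the other hand, whenever $\liminf_{r\to0}h(r)\log(1/r)=0$, there is a rigid circle domain with non-removable boundary and $\sum_j h(r_j)<\infty$.

The main tool is a Beltrami equation whose coefficient depends on the solution.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{circle domain} is a domain $\Omega\subset\hatc$ whose complementary components are points and closed round disks. It is \emph{rigid} if the only conformal maps from $\Omega$ onto circle domains are restrictions of M\"obius transformations. Rigidity is the uniqueness part of Koebe's uniformization problem. A solution of the existence part appears in the recent preprint \cite{OAIb}.

He and Schramm proved rigidity for countably connected circle domains \cite{HS93} and for those with boundary of $\sigma$-finite length \cite{HS94}. They conjectured that $\Omega$ is rigid exactly when $\partial\Omega$ is \emph{(conformally) removable}, meaning that every homeomorphism of $\hatc$ which is conformal off $\partial\Omega$ is M\"obius. Wider sufficient conditions were found in \cite{NY20} and \cite{Nta23}; see the survey \cite{NY26}.

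Both implications of the conjecture have now been decided. Rajala \cite{Raj25} constructed a rigid circle domain with non-removable boundary. The OpenAI preprint \cite{OAIa} proves that removability implies rigidity, and Ntalampekos \cite{Nta26} deduced that it is enough for the compact sets of point components to be removable. Rajala's domain fails this weaker condition too. These results leave open which circle domains are rigid. Our first theorem answers this question.

We always assume that $\infty\in\Omega$, and write $\mathcal C(\Omega)$ for the set of components of $\hatc\setminus\Omega$. For $u:\Omega\to\R$ and $p\in\mathcal C(\Omega)$ let
$$
\osc_p u=\inf\{\diam u(W\cap\Omega):\ W\supset p \text{ open}\}.
$$
We denote by $\mathcal D(\Omega)$ the space of continuous $u\in W^{1,2}_{\rm loc}(\Omega)$ with finite \emph{transboundary energy}
$$
\mathcal E(u)=\int_\Omega|\nabla u|^2\,dA+\sum_{p\in\mathcal C(\Omega)}(\osc_p u)^2 .
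$$
This is the energy that corresponds to Schramm's transboundary extremal length \cite{Sch95}.

\begin{theorem}\label{thm:char}
A circle domain $\Omega\ni\infty$ is rigid if and only if every $u\in\mathcal D(\Omega)$ has the following property: for almost every horizontal and almost every vertical line $L$, and all $a,b\in L\cap\Omega$,
\begin{equation}\label{eq:ug}
|u(a)-u(b)|\le\int_{[a,b]\cap\Omega}|\nabla u|\,ds+\sum_{\substack{p\in\mathcal C(\Omega)\\ p\cap[a,b]\ne\emptyset}}\osc_p u .
\end{equation}
\end{theorem}

The condition resembles removability for continuous Sobolev functions, except that only functions with square-summable oscillations are tested. This restriction is how the disks can make a domain rigid even though its point components are non-removable. We use both directions of Theorem \ref{thm:char} to obtain a sharp form of Rajala's theorem. Here $r_1,r_2,\ldots$ are the radii of the complementary disks of $\Omega$.

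\begin{theorem}\label{thm:sharp}
\leavevmode
\begin{itemize}
\item[(i)] Let $h:(0,\infty)\to(0,\infty)$ satisfy $\liminf_{r\to0}h(r)\log\frac1r=0$. Then there is a rigid circle domain $\Omega\ni\infty$ such that $\partial\Omega$ is non-removable and $\sum_jh(r_j)<\infty$.
\item[(ii)] If $\Omega\ni\infty$ is a rigid circle domain and $\sum_j1/\log(2+1/r_j)<\infty$, then $\partial\Omega$ is removable.
\end{itemize}
\end{theorem}

By (ii), the hypothesis on $h$ in (i) is necessary. In Rajala's example $\sum_jr_j=\infty$, whereas (i) gives examples with $\sum_jr_j^\alpha<\infty$ for all $\alpha>0$. Together with \cite{OAIa}, part (ii) proves the He--Schramm conjecture for all domains whose radii satisfy the logarithmic condition.

The example in (i) follows the scheme of \cite{Raj25}, in which nearly touching disks are placed on the two sides of a product of Cantor sets. As there, non-removability comes from the following theorem, where $\capa$ denotes logarithmic capacity.

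\begin{theorem}[\cite{Wu98}]\label{thm:wu}
If $E,F\subset\R$ are Cantor sets and $\capa(I\setminus F)<\capa(I)$ for some compact interval $I$, then $E\times F$ is non-removable.
\end{theorem}

The sufficiency in Theorem \ref{thm:char} is close to known results. Ntalampekos and Rajala \cite{NR} showed that a conformal map between circle domains is M\"obius if it satisfies the analogue of \eqref{eq:ug} on almost every curve. Since we have only lines, we use a comparison of flux and area, which is also how the proof in \cite{OAIa} ends. Uniqueness proofs based on the difference $f(z)-z$ go back to Shiffman \cite{Shi41}.

The main new step is the necessity. Given $u$, we construct quasiconformal maps $f_n$ that keep more and more disks round and are conformal away from a compact set $K$ of point components. Near $K$ they solve a conductivity equation. Making the conductivity very small steers the preimages of horizontal lines away from $K$, but it may also open points of $K$ into horizontal slits. We therefore let the conductivity depend on the solution, and restore it around every small cell whose image becomes too long. The limit of $f_n$ then maps $\Omega$ onto a circle domain. The preimages of most horizontal lines now cross $K$ only where $\re f_n$ varies much more than $u$. If $\Omega$ is rigid, the limit is the identity and \eqref{eq:ug} follows.

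The closest earlier work is \cite[Theorem 5.1]{OAIa}, which states that totally disconnected removable sets are removable for continuous $W^{1,2}$ functions. That paper also looks for a conformal map adapted to a given function, and it uses the same linear Beltrami equation and the equicontinuity of the imaginary part of its solutions. Its coefficient is prescribed, and its proof depends on the uniformization theory of \cite{OAIb}. Our proofs do not use the results of \cite{OAIa}, \cite{OAIb} or \cite{Nta26}.

\section{Proof of Theorem \ref{thm:char}: Sufficiency}\label{sec:suff}

\subsection{Complementary components}
We write $B(z,r)$ and $S(z,r)$ for open disks and circles, $\D=B(0,1)$, and $|A|$ for the Lebesgue outer measure of $A\subset\R$. The letter $C$ denotes absolute constants. Our statements are invariant under scaling, so in Sections \ref{sec:suff} and \ref{sec:nec} we assume that
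$$
X:=\hatc\setminus\Omega\subset\D .
$$
A map is \emph{normalized} if $f(z)=z+O(1/z)$ at $\infty$.

An \emph{enclosure} of $p\in\mathcal C(\Omega)$ is a bounded Jordan domain $V\supset p$ with $\partial V\subset\Omega$. Every neighborhood of $p$ contains the closure of an enclosure. Let $f$ be a normalized conformal map on $\Omega$. As $V$ shrinks to $p$, the closed Jordan domains bounded by $f(\partial V)$ shrink to a component $\hat f(p)\in\mathcal C(f(\Omega))$. They contain $f(V\cap\Omega)$ and the sets $\hat f(q)$, $q\subset V$, and $\hat f$ is a bijection. See \cite[Section 3]{NY20} for these standard facts.

We extend $u\in\mathcal D(\Omega)$ to an interval-valued function. Set $u[z]=\{u(z)\}$ for $z\in\Omega$, and
$$
u[z]=\Big[\liminf_{\Omega\ni\zeta\to p}u(\zeta),\ \limsup_{\Omega\ni\zeta\to p}u(\zeta)\Big]\quad\text{for } z\in p\in\mathcal C(\Omega).
$$
Let $u[A]=\bigcup_{z\in A}u[z]$. If $V$ is an enclosure of $p$, then $\diam u[V]=\diam u(V\cap\Omega)$, and this tends to $\osc_pu=|u[p]|$ as $V$ shrinks to $p$.

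\begin{lemma}\label{lem:ivt}
If $\gamma\subset\C$ is connected and $a,b\in\gamma\cap\Omega$, then $|u(a)-u(b)|\le|u[\gamma]|$.
\end{lemma}

\begin{proof}
If $t\notin u[\gamma]$, then the sets $\{z\in\gamma:u[z]\subset(-\infty,t)\}$ and $\{z\in\gamma:u[z]\subset(t,\infty)\}$ are relatively open and partition $\gamma$. So one of them is empty, and $t$ does not lie between $u(a)$ and $u(b)$.
\end{proof}

In particular, on almost every horizontal or vertical line, \eqref{eq:ug} holds for the segments that meet only finitely many components.

\subsection{An extension of bounded variation}
Assume that \eqref{eq:ug} holds as stated in Theorem \ref{thm:char}, and let $f$ be a conformal map from $\Omega$ onto a circle domain. After postcomposition with a M\"obius transformation, $f$ is normalized. We have to show that it is the identity.

Let $D_j$ be the complementary disks of $\Omega$, and let $r_j'\ge0$ be the radius of $\hat f(D_j)$. Define $\tilde f:\C\to\C$ to be $f$ on $\Omega$, and the center of $\hat f(p)$ on each $p\in\mathcal C(\Omega)$. This is a locally bounded Borel function.

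\begin{lemma}\label{lem:bv}
We have $\tilde f\in BV(B(0,3))$, and the measure $D\tilde f$ is carried by $\Omega\cup\bigcup_j\partial D_j$.
\end{lemma}

\begin{proof}
The oscillations of $\re f$ and $\im f$ at $p$ are at most $\diam\hat f(p)$, and these numbers are square-summable. So both functions agree in $B(0,3)$ with elements of $\mathcal D(\Omega)$. Let $L$ be a line on which both satisfy \eqref{eq:ug}, and which avoids the countably many point components $p$ with $\diam\hat f(p)>0$. We claim that for all $a,b\in L\cap B(0,3)$,
\begin{equation}\label{eq:bvline}
|\tilde f(a)-\tilde f(b)|\le2\int_{[a,b]\cap\Omega}|f'|\,ds+4\sum_jr_j'\,\#(\partial D_j\cap[a,b]).
\end{equation}
This is clear if $a,b\in\Omega$, or if they lie in the same component of $X$. Otherwise, if $a\in p\in\mathcal C(\Omega)$, let $a'$ be the point of $p\cap[a,b]$ closest to $b$. It is a limit of points of $\Omega\cap[a',b]$, and the values of $f$ at these points accumulate in $\hat f(p)$. Replacing $a$ by such points causes no error in the limit if $p$ is a point. If $p=D_j$, the error is at most $r_j'$, and $a'\in\partial D_j$. Treating $b$ in the same way gives \eqref{eq:bvline}.

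Integrating over horizontal and vertical lines, we find that the distributional derivatives of $\tilde f$ in $B(0,3)$ are dominated by a multiple of
$$
|f'|\chi_\Omega\,dA+\sum_jr_j'\,\mathcal H^1|_{\partial D_j}.
$$
This measure is finite in $B(0,3)$, because $\sum_jr_jr_j'<\infty$.
\end{proof}

\subsection{Comparison of flux and area}
Consider the complex measure $\partial\tilde f=\frac12(D_x-iD_y)\tilde f$. It equals $f'\,dA$ on $\Omega$. By the trace theorem for $BV$ functions \cite[Theorem 3.77]{AFP}, on $\partial D_j$ it equals $\frac12(f^+-f^-)\bar n\,d\mathcal H^1$, where $f^+$ and $f^-$ are the outer and inner traces of $\tilde f$ and $n$ is the outer normal. The inner trace is the center of $\hat f(D_j)$. The outer trace lies in $\hat f(D_j)$, since $\dist(\tilde f(z),\hat f(D_j))\to0$ as $z\to D_j$. Hence $|\partial\tilde f|(\partial D_j)\le\pi r_jr_j'$.

Let $\Omega^0=\Omega\cap B(0,2)$. The Gauss--Green formula, the normalization and Lemma \ref{lem:bv} give
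$$
4\pi=\frac12\int_{S(0,2)}f\,\bar n\,ds=\partial\tilde f(B(0,2))\le\re\int_{\Omega^0}f'\,dA+\pi\sum_jr_jr_j' .
$$
By the area theorem, $f(S(0,2))$ bounds an area of at most $4\pi$. Therefore
$$
\int_{\Omega^0}|f'|^2\,dA+\pi\sum_j(r_j')^2\le4\pi,\qquad\area(\Omega^0)+\pi\sum_jr_j^2\le4\pi .
$$
The three inequalities together yield
$$
\int_{\Omega^0}|f'-1|^2\,dA+\pi\sum_j(r_j-r_j')^2\le0 .
$$
So $f$ is the identity, and $\Omega$ is rigid. \qed

\section{Proof of Theorem \ref{thm:char}: Necessity}\label{sec:nec}

Let $\Omega$ be rigid and fix $u\in\mathcal D(\Omega)$. By rotation it suffices to prove \eqref{eq:ug} for horizontal lines. In this section $D_1,D_2,\ldots$ is a list of all complementary disks \emph{and} all point components at which $u$ has positive oscillation. The latter are regarded as disks of radius $r_j=0$. The list may be finite or empty. We set
$$
\omega_j=\osc_{D_j}u,\qquad\Omega_m=\hatc\setminus\bigcup_{j\le m}D_j\supset\Omega .
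$$

\subsection{Distortion estimates}
An \emph{$m$-map} is a homeomorphism $f$ of $\hatc$ with the following properties:
\begin{itemize}
\item $f$ is quasiconformal in $\Omega_m$, and conformal and normalized outside $\overline\D$;
\item $f(D_j)$ is a closed disk or a point for each $j\le m$;
\item $|\nabla\im f|^2\le J_f$ almost everywhere in $\Omega_m$, where $J_f$ is the Jacobian.
\end{itemize}
The normalization implies that $f(\D)\subset B(0,2)$, so
\begin{equation}\label{eq:area}
\int_{\Omega_m\cap\D}J_f\,dA+\frac\pi4\sum_{j\le m}(\diam f(D_j))^2\le4\pi .
\end{equation}
The next lemma is a length--area estimate of the kind introduced in \cite{Sch95}.

\begin{lemma}\label{lem:dist}
Let $p\in\mathcal C(\Omega)$, let $W\subset\D$ be an open neighborhood of $p$, and let $\epsilon>0$. There is an open set $W'$, $p\subset W'\subset W$, such that the following hold for every $m$ and every $m$-map $f$, provided that $p$ is a point or one of $D_1,\ldots,D_m$:
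\begin{itemize}
\item[(a)] $\dist(\im f(\zeta),\im f(p))\le\epsilon$ for all $\zeta\in W'$;
\item[(b)] if $f$ is conformal in $W\cap\Omega_m$, then $\dist(f(\zeta),f(p))\le\epsilon$ for all $\zeta\in W'$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to find a disk around each $z\in p$, independent of $m$ and $f$, on which the estimates hold. Fix a large $N\in\N$. Only finitely many $D_j$ have diameter above a given positive number, and those different from $p$ have positive distance from $z$. So we can choose radii $t_1,\ldots,t_N$ with $B(z,t_1)\subset W$ and $t_{i+1}<t_i/4$ such that no $D_j\ne p$ meets two of the annuli $A_i=\{t_i/2<|\zeta-z|<t_i\}$.

Let $w=\im f$ in case (a), and $w=\re(e^{i\theta}f)$ with arbitrary $\theta\in\R$ in case (b). Then $|\nabla w|^2\le J_f$ in $W\cap\Omega_m$, so for almost every $t<t_1$,
$$
|w(S(z,t)\setminus p)|\le\ell(t):=\int_{S(z,t)\cap\Omega_m}J_f^{1/2}\,ds+\sum_{D_j\cap S(z,t)\ne\emptyset}\diam f(D_j).
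$$
Here and below the sums are restricted to $j\le m$ with $D_j\ne p$.

A disk $D_j$ that meets $A_i$ meets $S(z,t)$ for a set of $t\in(t_i/2,t_i)$ of measure at most $d_j=\min\{2r_j,t_i\}$. It also contains a disk of diameter $d_j$ lying in $B(z,2t_i)$, so $\sum d_j^2\le16t_i^2$. By the Cauchy--Schwarz inequality, the mean of $\ell$ over $(t_i/2,t_i)$ is at most $Ce_i^{1/2}$, where
$$
e_i=\int_{A_i\cap\Omega_m}J_f\,dA+\sum_{D_j\cap A_i\ne\emptyset}(\diam f(D_j))^2 .
$$
By \eqref{eq:area} we have $\sum_ie_i\le16$. Thus, if $N$ is large in terms of $\epsilon$, there is $t\in(t_N/2,t_1)$ with $|w(S(z,t)\setminus p)|\le\epsilon$.

Since $f$ is a homeomorphism, $w(\overline{B(z,t)})=w(S(z,t))$. This interval contains $w(z)\in w(p)$, and its part outside $w(p)$ has measure at most $\epsilon$. So $\dist(w(\zeta),w(p))\le\epsilon$ for $\zeta\in B(z,t_N/2)$. This proves (a). It also proves (b), because $\theta$ is arbitrary and $f(p)$ is convex.
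\end{proof}

\subsection{A coefficient that depends on the solution}

\begin{lemma}\label{lem:fixed}
Let $0<\lambda_0<1$ and let $\Lambda\subset\Omega_m\cap\D$ be compact. Suppose that to every continuous $f:\Omega_m\cap\C\to\C$ we assign a measurable function $\lambda_f:\C\to[0,\lambda_0]$ vanishing outside $\Lambda$, in such a way that $\lambda_{f_i}\to\lambda_f$ uniformly whenever $f_i\to f$ locally uniformly. Then there is an $m$-map $f$ such that, almost everywhere in $\Omega_m$,
\begin{equation}\label{eq:belt}
f_{\bar z}=\lambda_f\,\overline{f_z}\qquad\text{and}\qquad|\nabla\im f|^2=\frac{1-\lambda_f}{1+\lambda_f}\,J_f .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the closed convex set of those $\nu\in L^2(\C)$ that satisfy $|\nu|\le\lambda_0\chi_\Lambda$. For $\nu\in\mathcal B$, the equation $\varphi_{\bar z}=\nu\overline{\varphi_z}$ has a unique normalized solution $\varphi_\nu\in W^{1,2}_{\rm loc}(\C)$, and it is a quasiconformal homeomorphism \cite[Chapters 5 and 6]{AIM}. Its derivative $\xi_\nu=(\varphi_\nu)_{\bar z}$ is the fixed point of the $L^2$-contraction $\xi\mapsto\nu(1+\overline{\mathbf S\xi})$, where $\mathbf S$ is the Beurling transform. The maps $\varphi_\nu$ are uniformly quasiconformal and form a normal family. If $\nu_i\to\nu$ in $\mathcal B$, then
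$$
(1-\lambda_0)\|\xi_{\nu_i}-\xi_\nu\|_2\le\|(\nu_i-\nu)(1+\overline{\mathbf S\xi_\nu})\|_2\to0,
$$
and consequently $\varphi_{\nu_i}\to\varphi_\nu$ uniformly.

By Koebe's theorem, there is a unique normalized conformal map $\kappa_\nu$ from the finitely connected domain $\varphi_\nu(\Omega_m)$ onto a circle domain. Let $f_\nu=\kappa_\nu\circ\varphi_\nu$, and define $\mathcal T:\mathcal B\to\mathcal B$ by
$$
\mathcal T(\nu)=\lambda_{f_\nu}\,\frac{\overline{\kappa_\nu'\circ\varphi_\nu}}{\kappa_\nu'\circ\varphi_\nu}\quad\text{on }\Lambda,\qquad\mathcal T(\nu)=0\quad\text{elsewhere}.
$$
Every sequence in $\mathcal B$ has a subsequence along which $\varphi_{\nu_i}$ converges uniformly to a quasiconformal homeomorphism $\varphi$. Then $\kappa_{\nu_i}$ converges locally uniformly to the normalized Koebe map of $\varphi(\Omega_m)$. Indeed, by the kernel theorem every subsequential limit maps $\varphi(\Omega_m)$ onto a circle domain, and such a map is unique; see \cite[Chapter V, \S\S5--6]{Gol}. Hence $\mathcal T(\nu_i)$ converges uniformly. If $\nu_i\to\nu$, then $\varphi=\varphi_\nu$ and the limit is $\mathcal T(\nu)$. So $\mathcal T$ is continuous and has precompact image, and Schauder's theorem gives a fixed point $\nu$.

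By the chain rule, $f=f_\nu$ satisfies the first equation in \eqref{eq:belt}. With $f=w+iv$ and $\sigma=(1-\lambda_f)/(1+\lambda_f)$, that equation reads $v_y=\sigma w_x$, $v_x=-\sigma w_y$. This gives $|\nabla v|^2=\sigma J_f$. Finally, $f$ extends homeomorphically to the boundary circles by Carath\'eodory's theorem, and then radially to the disks. The extension is an $m$-map.
\end{proof}

\subsection{Construction of the maps $f_n$}
Fix $0<\eta<1$. Using Lemma \ref{lem:dist}(a), choose for each $j$ an enclosure $N_j\subset\D$ of $D_j$, contained in the $\eta2^{-j}$-neighborhood of $D_j$, such that
\begin{equation}\label{eq:Nj}
\diam u[N_j]\le\omega_j+\eta2^{-j},\qquad\diam\im f(N_j)\le\diam f(D_j)+2^{-j}
\end{equation}
for all $m$-maps $f$ with $m\ge j$. Define the compact sets
$$
K_m=X\setminus\bigcup_{j\le m}N_j,\qquad K=\bigcap_mK_m .
$$
Every $z\in K$ is a point component at which $u$ has zero oscillation. For $z\in K$ and $k\in\N$ we choose the following objects, in this order.
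\begin{itemize}
\item[(C1)] An enclosure $V\subset\D$ of $\{z\}$ with $\diam u[V]\le\eta2^{-k}$.
\item[(C2)] A domain $G$ with $\partial V\cup(\hatc\setminus\D)\subset G$ and $\overline G\subset\Omega$, and a number $0<d<2^{-k-1}$, such that $f(G)$ contains the $d$-neighborhood of $f(\partial V)$ for every normalized conformal map $f$ on $G$.
\item[(C3)] An open disk $Q^*$ centered at $z$, whose concentric double $2Q^*$ lies in $V\setminus\overline G$, such that $\diam\im f(2Q^*)<d$ for all $m$ and all $m$-maps $f$.
\item[(C4)] An enclosure $Q\subset Q^*$ of $\{z\}$ such that $\diam f(Q)\le2^{-k}$ for all $m$ and all $m$-maps $f$ that are conformal in $Q^*\cap\Omega_m$.
\end{itemize}
The number $d$ exists by the Koebe one-quarter theorem, because the normalized conformal maps on $G$ form a compact family. Choices (C3) and (C4) are possible by parts (a) and (b) of Lemma \ref{lem:dist}.

For each $k$ select a finite family $\mathcal Q_k$ of the sets $Q$ that covers $K$. We call its members \emph{cells of level $k$}. Each cell carries its level and its associated $V,G,d,Q^*$.

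\begin{proposition}\label{prop:maps}
For each $n\in\N$ there are $m=m_n\ge n$, an $m$-map $f_n$, and a measurable set $Y_n\subset\R$ with $|Y_n|\le1/n$, such that
\begin{itemize}
\item[(i)] $f_n$ is conformal at all points of $\Omega_m$ outside the $\frac1n$-neighborhood of $K$;
\item[(ii)] $\diam f_n(Q)\le2^{1-k}$ for all $Q\in\mathcal Q_k$ with $k\le n$;
\item[(iii)] $\big|u[K_m\cap f_n^{-1}(\R+iy)]\big|\le16\eta$ for all $y\in\R\setminus Y_n$.
\end{itemize}
\end{proposition}

\begin{proof}
In this proof we consider only the finitely many cells of level at most $n$. Let $U\subset\D$ be an open set that contains $K$, lies in its $\frac1n$-neighborhood, and avoids the sets $\overline G$ of all cells. Choose $m\ge n$ with $K_m\subset U$. Since $K_m\subset\Omega_m$, there is $\rho>0$ such that the closed $2\rho$-neighborhood $\Lambda$ of $K_m$ lies in $U\cap\Omega_m$ and every $Q^*$ has radius greater than $3\rho$. Cover $K_m$ by disks $B(z_i,\rho)$, $1\le i\le N$, centered in $K_m$. Choose $0<\sigma_0<1$ with $11N\sqrt{\sigma_0}\le1/n$, and put $\lambda_0=(1-\sigma_0)/(1+\sigma_0)$.

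For a cell $Q$ of level $k$ let
$$
\theta_Q(f)=\min\big\{1,\max\{0,\,2^k\diam f(\partial Q)-1\}\big\},
$$
and define
$$
\lambda_f=\lambda_0\,\chi_\Lambda\prod_Q\big(1-\theta_Q(f)\chi_{Q^*}\big).
$$
The curves $\partial Q$ are compact subsets of $\Omega_m$, so Lemma \ref{lem:fixed} applies. Let $f=f_n$ be the $m$-map that it provides, and let $v=\im f$. Property (i) holds because $\Lambda\subset U$. For the same reason, $f$ is conformal in the domain $G$ of each cell.

To prove (ii), note that $\diam f(Q)=\diam f(\partial Q)$. If this exceeds $2^{1-k}$, then $\theta_Q(f)=1$ and $\lambda_f=0$ on $Q^*$. So $f$ is conformal in $Q^*\cap\Omega_m$, which contradicts (C4).

Call a cell \emph{active} if $\theta_Q(f)>0$, and let $T$ be the union of the disks $2Q^*$ of the active cells. Suppose that $B(z_i,\rho)\not\subset T$. By the choice of $\rho$, the disk $B(z_i,2\rho)$ then avoids $Q^*$ for every active $Q$, so $\lambda_f=\lambda_0$ there. From \eqref{eq:belt} and \eqref{eq:area} we get $\int_{B(z_i,2\rho)}|\nabla v|^2\,dA\le4\pi\sigma_0$. Since $f$ is a homeomorphism,
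$$
\diam v(B(z_i,\rho))\le\frac1\rho\int_\rho^{2\rho}\int_{S(z_i,t)}|\nabla v|\,ds\,dt\le(3\pi\cdot4\pi\sigma_0)^{1/2}\le11\sqrt{\sigma_0}.
$$
Let $Y_n$ be the union of the intervals $v(B(z_i,\rho))$ over these indices $i$. Then $|Y_n|\le1/n$, and
\begin{equation}\label{eq:inT}
K_m\cap f^{-1}(\R+iy)\subset T\qquad\text{for }y\notin Y_n .
\end{equation}

Now let $Q$ be an active cell of level $k$. The connected set $A=f(2Q^*)$ has diameter greater than $2^{-k}$, and its height is less than $d<2^{-k-1}$ by (C3). So the interval $\re A$ has length at least $2^{-k-1}$. Moreover $A\subset f(V)\setminus f(G)$, so $\dist(A,f(\partial V))\ge d$ by (C2). Every point of the rectangle $\re A\times\im A$ is at distance less than $d$ from $A$. Hence this rectangle lies in $f(V)$. If the line $\R+iy$ meets $A$, then by (C1) the segment $J_Q=\re A+iy$ satisfies
$$
\diam u[f^{-1}(J_Q)]\le\eta2^{-k}\le2\eta\,\operatorname{length}(J_Q).
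$$
These finitely many segments cover $f(T)\cap(\R+iy)$, and their union has length at most $4$. Choose a subfamily with the same union and with overlap at most two. Its total length is at most $8$, so $|u[T\cap f^{-1}(\R+iy)]|\le16\eta$. Together with \eqref{eq:inT} this proves (iii).
\end{proof}

\subsection{The limit map}
The maps $f_n$ are normalized and satisfy $f_n(\D)\subset B(0,2)$. By Proposition \ref{prop:maps}(i), Montel's theorem and Hurwitz's theorem, a subsequence converges locally uniformly in $\Omega$ to a normalized conformal map $f$. We restrict to this subsequence.

\begin{proposition}\label{prop:limit}
The image $f(\Omega)$ is a circle domain.
\end{proposition}

\begin{proof}
Let $p\in\mathcal C(\Omega)$. If $p$ meets $K$, then $p$ is a point and lies in a cell $Q$ of every level $k$. Proposition \ref{prop:maps}(ii) gives $\diam f(\partial Q)\le2^{1-k}$, so $\hat f(p)$ is a point.

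Otherwise $p$ has positive distance from $K$. Then there is a neighborhood $W$ of $p$ such that, for large $n$, the map $f_n$ is conformal in $W\cap\Omega_{m_n}$ and $f_n(p)$ is a disk or a point. Along a further subsequence, $f_n(p)$ converges in the Hausdorff metric to a closed disk or point $p'$.

For every enclosure $V$ of $p$, the curve $f_n(\partial V)$ surrounds $f_n(p)$. So $p'$ lies in the closed Jordan domain bounded by $f(\partial V)$, and therefore $p'\subset\hat f(p)$. Conversely, given $\epsilon>0$, Lemma \ref{lem:dist}(b) provides an enclosure $V$ such that $f_n(\partial V)$ lies within distance $\epsilon$ of $f_n(p)$ for all large $n$. Then $f(\partial V)$ lies in the closed $\epsilon$-neighborhood of $p'$. This neighborhood is a disk, so it also contains $\hat f(p)$. Thus $\hat f(p)=p'$.
\end{proof}

Since $\Omega$ is rigid and $f$ is normalized, we conclude that
\begin{equation}\label{eq:id}
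f_n\to\operatorname{id}\quad\text{locally uniformly in }\Omega .
\end{equation}

\subsection{The upper gradient inequality}
Let $R=[\alpha,\beta]\times[y_1,y_2]$ be a rectangle whose vertical sides lie in $\Omega$, and put $I_y=[\alpha,\beta]+iy$. For $A\subset\C$ let $\ell(A)$ be the measure of the set of $y\in[y_1,y_2]$ for which $I_y$ meets $A$. We claim that
\begin{equation}\label{eq:rect}
\int_{y_1}^{y_2}|u(\alpha+iy)-u(\beta+iy)|\,dy\le\int_{R\cap\Omega}|\nabla u|\,dA+\sum_j\omega_j\,\ell(D_j).
\end{equation}

Let $n$ be large, $y\in[y_1,y_2]\setminus Y_n$, and $\gamma=f_n^{-1}(I_y)$. By \eqref{eq:id}, the endpoints $a_n(y)$ and $b_n(y)$ of $\gamma$ lie in $\Omega$, and they converge to $\alpha+iy$ and $\beta+iy$ uniformly in $y$. The set $X$ is covered by $K_{m_n}$ and the sets $N_j$, $j\le m_n$. So Lemma \ref{lem:ivt}, \eqref{eq:Nj} and Proposition \ref{prop:maps}(iii) give
\begin{equation}\label{eq:three}
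|u(a_n(y))-u(b_n(y))|\le|u(\gamma\cap\Omega)|+\sum_{\substack{j\le m_n\\ I_y\cap f_n(N_j)\ne\emptyset}}(\omega_j+\eta2^{-j})+16\eta .
\end{equation}
We integrate over $y\in[y_1,y_2]\setminus Y_n$ and let $n\to\infty$. The left side tends to the left side of \eqref{eq:rect}.

Consider the first term on the right. The function $u\circ f_n^{-1}$ is continuous and belongs to $W^{1,2}_{\rm loc}(f_n(\Omega))$. With $v_n=\im f_n$, the chain rule and a change of variables bound the integral of this term by
$$
\int_{R\cap f_n(\Omega)}|\partial_x(u\circ f_n^{-1})|\,dA\le\int_{\Omega\cap f_n^{-1}(R)}|\nabla u||\nabla v_n|\,dA .
$$
On compact subsets of $\Omega\cap\C$ we have $|\nabla v_n|\to1$ uniformly and $\limsup_n\chi_{f_n^{-1}(R)}\le\chi_R$. Also $\int_{\Omega\cap f_n^{-1}(R)}|\nabla v_n|^2\,dA\le\area(R)$, because $|\nabla v_n|^2\le J_{f_n}$. Since $\nabla u\in L^2(\Omega)$, the Cauchy--Schwarz inequality shows that the contribution from outside a large compact set is small, uniformly in $n$. So the upper limit is at most $\int_{R\cap\Omega}|\nabla u|\,dA$.

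The integral of the second term is at most
$$
\sum_{j\le m_n}(\omega_j+\eta2^{-j})\,\ell(f_n(N_j)).
$$
By \eqref{eq:Nj} and \eqref{eq:area}, we have $\sum_{j\le m_n}\ell(f_n(N_j))^2\le C$. As $\sum_j\omega_j^2<\infty$, the tails of the displayed sum are small uniformly in $n$. Let $D_j^\eta$ be the closed $2\eta2^{-j}$-neighborhood of $D_j$. For fixed $j$, applying \eqref{eq:id} on $\partial N_j$ shows that $f_n(N_j)\subset D_j^\eta$ for large $n$. So the upper limit is at most $\sum_j(\omega_j+\eta2^{-j})\,\ell(D_j^\eta)$.

The resulting inequality no longer involves the maps $f_n$, and it holds for every $\eta\in(0,1)$. As $\eta\to0$ we have $\ell(D_j^\eta)\to\ell(D_j)$, and $\ell(D_j^\eta)\le2r_j+2^{2-j}$. Dominated convergence gives \eqref{eq:rect}.

The right side of \eqref{eq:rect} is finite. It is the integral over $[y_1,y_2]$ of the right side of \eqref{eq:ug} for the segment $I_y$. By Lebesgue's differentiation theorem, for almost every $y$ inequality \eqref{eq:ug} holds whenever $a,b\in\Omega\cap(\R+iy)$ have rational real parts. General $a,b$ are approximated from inside $[a,b]$. This completes the proof of Theorem \ref{thm:char}. \qed

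\begin{remark}
Rigidity was used only to obtain \eqref{eq:id}. If $X$ is totally disconnected, the proof of Proposition \ref{prop:limit} shows that every $\hat f(p)$ is a point, so $f$ extends to a homeomorphism of $\hatc$. In that case removability of $X$ already gives \eqref{eq:id}. We thus obtain a proof of \cite[Theorem 5.1]{OAIa} that needs only the finitely connected uniformization theorem.
\end{remark}

\section{Proof of Theorem \ref{thm:sharp}: A counterexample with small disks}

\subsection{Construction of $\Omega$}
Let $h$ be as in part (i). Start with $t_0=1$, $E_0=[-1,1]$ and $F_0=[0,1]$. Suppose that $E_{k-1}$ consists of $2^{k-1}$ disjoint closed intervals of length $2t_{k-1}$, and that $F_{k-1}$ is a finite union of non-degenerate closed intervals with rational endpoints.

Choose $M_k\in\N$ and $\rho_k>0$ such that the endpoints of $F_{k-1}$ are multiples of $s_k=1/M_k$ and
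\begin{equation}\label{eq:param}
s_k\le\frac{t_{k-1}}{10},\quad\rho_k\le\frac{s_k}{10},\quad\frac{2^k\log(1/\rho_k)}{M_k}\le\frac1k,\quad2^{k+1}M_kh(\rho_k)\le2^{-k}.
\end{equation}
To see that this is possible, let $q$ be a common denominator of the endpoints and take $M_k=q\lceil k2^k\log(1/\rho_k)\rceil$. All four inequalities then hold if $\rho_k$ and $h(\rho_k)\log(1/\rho_k)$ are small enough. Next choose a rational $t_k$ with
\begin{equation}\label{eq:tk}
0<t_k\le\frac{\rho_k}{10},\qquad\frac{M_k}{\log(1/t_k)}\le\frac{2^{-k}}{10}.
\end{equation}

Bisect the intervals of $E_{k-1}$, and let $\mathcal X_k$ be the set of midpoints of the $2^k$ halves. Divide $F_{k-1}$ into intervals of length $s_k$, and let $\mathcal Y_k$ be the set of their midpoints, so that $\#\mathcal Y_k\le M_k$. Put
$$
E_k=\bigcup_{x\in\mathcal X_k}[x-t_k,x+t_k],\qquad F_k=F_{k-1}\setminus\bigcup_{y\in\mathcal Y_k}(y-t_k,y+t_k).
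$$
For $x\in\mathcal X_k$ and $y\in\mathcal Y_k$, let $P$ be the closed axis-parallel square with side $s_k$ and center $x+iy$. Let $D^\pm(P)$ be the closed disks with radius $\rho_k$ and centers $x\pm(\rho_k+2t_k)+iy$. These are the squares and disks of \emph{generation $k$}. The squares have disjoint interiors and lie in $E_{k-1}\times F_{k-1}$. The disks lie in the interiors of their squares and avoid $E_k\times\R$.

The sets $E=\bigcap_kE_k$ and $F=\bigcap_kF_k$ are Cantor sets, and $|E|=0$. The disks of all generations are disjoint from each other and from $E\times F$, and they accumulate only at $E\times F$. Hence the complement $\Omega$ of the union of $E\times F$ and all the disks is a circle domain, and $E\times F\subset\partial\Omega$. By \eqref{eq:param}, its radii satisfy $\sum_jh(r_j)\le1$.

\subsection{Non-removability of $\partial\Omega$}
The set $[0,1]\setminus F$ consists of at most $M_k$ intervals of capacity $t_k/2$ for each $k$. The subadditivity of capacity \cite[Corollary 9.13]{Pom} and \eqref{eq:tk} give
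$$
\frac1{\log\big(2/\capa([0,1]\setminus F)\big)}\le\sum_{k=1}^\infty\frac{M_k}{\log(4/t_k)}\le\frac1{10}.
$$
So $\capa([0,1]\setminus F)\le2e^{-10}<\frac14=\capa([0,1])$. By Theorem \ref{thm:wu} the set $E\times F$ is non-removable, and hence so is $\partial\Omega$.

\subsection{Rigidity of $\Omega$}
We verify the condition in Theorem \ref{thm:char}. Fix $u\in\mathcal D(\Omega)$. A vertical line with abscissa outside $E$, or a horizontal line with ordinate outside $F$, meets only finitely many complementary components. Such lines are handled by Lemma \ref{lem:ivt}. It remains to treat the horizontal lines with ordinate in $F$.

\begin{lemma}\label{lem:square}
Let $P$ be a square of generation $k$ with center $x+iy$, and let
$$
e(P)=\int_{P\cap\Omega}|\nabla u|^2\,dA+(\osc_{D^+(P)}u)^2+(\osc_{D^-(P)}u)^2 .
$$
Then the vertical sides of $P$ lie in $\Omega$, and
$$
\int_{y-s_k/2}^{y+s_k/2}\big|u(x+\tfrac{s_k}2+it)-u(x-\tfrac{s_k}2+it)\big|\,dt\le Cs_k\Big(e(P)\log\frac1{\rho_k}\Big)^{1/2}.
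$$
\end{lemma}

\begin{proof}
Write $D^\pm=D^\pm(P)$. Disks of earlier generations avoid $P$, while $E\times F$ and the disks of later generations lie in $E_k\times F_k$. So the part of $P\setminus(D^+\cup D^-)$ outside $[x-t_k,x+t_k]\times F_k$ is contained in $\Omega$.

Join a point $\zeta$ on the right side of $P$ to $\partial D^+$ by the segment that points to the center of $D^+$. For almost every $\zeta$, the distance from $u(\zeta)$ to $u[D^+]$ is at most the integral of $|\nabla u|$ over this segment. The center of $D^+$ is at distance between $s_k/4$ and $s_k/2$ from the right side. So the angle of the segment is a uniformly bi-Lipschitz function of $\im\zeta/s_k$. Using polar coordinates and the Cauchy--Schwarz inequality, we see that the mean of $\dist(u(\zeta),u[D^+])$ over the right side is at most $C(e(P)\log(s_k/\rho_k))^{1/2}$. The same holds for the left side and $D^-$.

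At each height in $(y-t_k,y+t_k)$, the disks $D^-$ and $D^+$ are joined in $\Omega$ by a horizontal segment of length at most $5t_k$. Averaging over these segments gives $\dist(u[D^-],u[D^+])\le Ce(P)^{1/2}$. Finally, the intervals $u[D^\pm]$ have length at most $e(P)^{1/2}$. The lemma follows by adding these estimates.
\end{proof}

For $t\in F$ let
$$
\Delta_k(t)=\sum_{x\in\mathcal X_k}\big|u(x+\tfrac{s_k}2+it)-u(x-\tfrac{s_k}2+it)\big| .
$$
There are at most $2^kM_k$ squares of generation $k$, and $\sum_Pe(P)\le\mathcal E(u)$. By Lemma \ref{lem:square}, the Cauchy--Schwarz inequality and \eqref{eq:param},
$$
\int_F\Delta_k\,dt\le Cs_k\Big(2^kM_k\,\mathcal E(u)\log\frac1{\rho_k}\Big)^{1/2}\le C\Big(\frac{\mathcal E(u)}k\Big)^{1/2}.
$$
By Fatou's lemma, $\liminf_k\Delta_k(t)=0$ for almost every $t\in F$.

Let $a,b\in\Omega\cap(\R+it)$. For large $k$ these points lie outside the squares of generation $k$. Remove from $[a,b]$ the open segments $(x-\frac{s_k}2,x+\frac{s_k}2)+it$, $x\in\mathcal X_k$. The remaining segments have endpoints in $\Omega$. The only components they meet are disks of generation less than $k$, and no disk meets two of them. Applying Lemma \ref{lem:ivt} to each one, we obtain \eqref{eq:ug} with the additional term $\Delta_k(t)$ on the right. Letting $k\to\infty$ along a subsequence proves \eqref{eq:ug} for almost every $t\in F$. So $\Omega$ is rigid, and Theorem \ref{thm:sharp}(i) is proved. \qed

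\section{Proof of Theorem \ref{thm:sharp}: Sharpness}

Let $\Omega$ be as in part (ii). After scaling and reordering, its complement lies in $\D$ and its disks $D_j=\overline{B(c_j,r_j)}$ satisfy $\frac14>r_1\ge r_2\ge\cdots$. Put $L_j=\log(1/r_j)$ and $B_j=B(c_j,\sqrt{r_j})$. Then $\sum_j1/L_j<\infty$, and in particular $\sum_j\sqrt{r_j}<\infty$.

\subsection{Reducing the oscillation on the disks}

\begin{lemma}\label{lem:modify}
Let $u:\C\to\R$ be continuous and compactly supported, with $u|_\Omega\in W^{1,2}(\Omega)$. For every $n$ there is a continuous $\tilde u:\C\to\R$ such that $\tilde u|_\Omega\in\mathcal D(\Omega)$ and $\tilde u=u$ outside $\bigcup_{j>n}B_j$.
\end{lemma}

\begin{proof}
If there are only finitely many disks, take $\tilde u=u$. Otherwise, let $\psi_j$ equal $1$ on $D_j$, $0$ outside $B_j$, and $\frac2{L_j}\log\frac{\sqrt{r_j}}{|z-c_j|}$ in between. Then $\int|\nabla\psi_j|^2\,dA=4\pi/L_j$.

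We first show that
\begin{equation}\label{eq:psi}
\sum_{j>i}(\diam\psi_i(D_j))^2\le\frac C{L_i}.
\end{equation}
If $j>i$, then $r_j\le r_i$ and $D_j\cap D_i=\emptyset$, so $|z-c_i|$ varies by at most a factor of $3$ on $D_j$. Hence
$$
(\diam\psi_i(D_j))^2\le\frac C{L_i^2}\int_{D_j}\frac{dA}{|z-c_i|^2}.
$$
Only the disks that meet $B_i$ contribute, and these lie in $\{r_i\le|z-c_i|\le3\sqrt{r_i}\}$. Summing over them gives \eqref{eq:psi}.

Choose $A_k$-Lipschitz functions $u_k$ with $|u-u_k|\le2^{-k}$ and $A_1\le A_2\le\cdots$. Then choose $n\le n_1<n_2<\cdots$ such that
\begin{equation}\label{eq:nk}
A_k^2\sum_{j>n_k}r_j\le4^{-k}.
\end{equation}
Let $\Psi_1=0$ and $\Psi_k=\max\{\psi_j:n_1<j\le n_k\}$ for $k\ge2$. The functions $\phi_k=\Psi_{k+1}-\Psi_k$ are non-negative and satisfy $\sum_k\phi_k\le1$. Moreover, $\phi_k$ vanishes outside $\bigcup_{j>n_k}B_j$. Define
$$
\tilde u=u+\sum_{k=1}^\infty\phi_k\,(u_k-u).
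$$
The series converges uniformly, so $\tilde u$ is continuous. It agrees with $u$ outside $\bigcup_{j>n}B_j$.

In $\Omega$, the gradient of the $N$th partial sum is
$$
(1-\Psi_{N+1})\nabla u+\sum_{k\le N}\phi_k\nabla u_k+\sum_{k\le N}(u_k-u)\nabla\phi_k .
$$
By \eqref{eq:nk} we have $\|\phi_k\nabla u_k\|_2\le\sqrt\pi\,2^{-k}$. Also $\|\nabla\Psi_k\|_2^2\le\sum_j4\pi/L_j$ for all $k$. So these gradients are bounded in $L^2(\Omega)$, and $\tilde u$ has finite Dirichlet energy in $\Omega$.

By continuity, $\tilde u$ has zero oscillation at the point components. Suppose that $n_q<j\le n_{q+1}$. On $D_j$ we have $\Psi_k=1$ for $k>q$. Thus $\sum_{k\le q}\phi_k=1$ and $\tilde u=\sum_{k\le q}\phi_ku_k$ there. For $z,z'\in D_j$ it follows that
$$
\tilde u(z)-\tilde u(z')=\sum_{k\le q}\phi_k(z)\big(u_k(z)-u_k(z')\big)+\sum_{k\le q}\big(\phi_k(z)-\phi_k(z')\big)\big(u_k(z')-u(z')\big).
$$
For $k\le q$ the function $\Psi_k$ involves only $\psi_i$ with $i<j$, and $\Psi_{q+1}$ is constant on $D_j$. Therefore
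$$
\osc_{D_j}\tilde u\le2A_qr_j+2\max_{i<j}\diam\psi_i(D_j).
$$
The right side is square-summable over $j>n_1$ by \eqref{eq:nk} and \eqref{eq:psi}. So $\tilde u|_\Omega\in\mathcal D(\Omega)$.
\end{proof}

\subsection{Removability of $\partial\Omega$}
Let $g$ be a homeomorphism of $\hatc$ that is conformal off $\partial\Omega$. We may assume that $g(\infty)=\infty$. Since $g$ is injective, $\int_{A\setminus\partial\Omega}|g'|^2\,dA<\infty$ for every bounded Borel set $A$. Let $u$ be $\re g$ or $\im g$, multiplied by a smooth compactly supported function that equals $1$ on $B(0,2)$.

Fix $n$, and let $\tilde u$ be given by Lemma \ref{lem:modify}. Since $\Omega$ is rigid, Theorem \ref{thm:char} applies to $\tilde u$. Consider a horizontal or vertical line $L$ that avoids $\bigcup_{j>n}B_j$. Then $\tilde u=u$ on $L$, and $L$ meets only finitely many disks. The set $L\cap\Omega$ is dense in $L\setminus\bigcup_jD_j$. So for almost every such $L$, inequality \eqref{eq:ug} and continuity give
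$$
|u(a)-u(b)|\le\int_{[a,b]\cap\Omega}|\nabla\tilde u|\,ds<\infty
$$
whenever $[a,b]$ lies in the closure of a component of $L\setminus\bigcup_jD_j$. For almost every $L$, the function $u$ is also absolutely continuous on the chords $L\cap D_j$, because it has finite energy in the interior of $D_j$. Hence $u$ is absolutely continuous on $L$, and its derivative vanishes almost everywhere on $L\cap\partial\Omega$.

In each direction, the lines that meet $\bigcup_{j>n}B_j$ have measure at most $2\sum_{j>n}\sqrt{r_j}$, which tends to $0$ as $n\to\infty$. So the conclusion holds for almost every horizontal and vertical line. It follows that $g\in W^{1,2}_{\rm loc}(\C)$ and $g_{\bar z}=0$ almost everywhere. By Weyl's lemma, $g$ is a M\"obius transformation. This proves Theorem \ref{thm:sharp}(ii). \qed

\end{document}
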